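\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\supp}{\operatorname{supp}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{Def}{Definition}

\begin{document}

\title{Precise slowdown asymptotics for random walks\\ among neutral and biased sites}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random walk in an i.i.d.\ environment on $\Z^d$ in which every site is either
\emph{neutral} or \emph{biased} in a fixed direction. Sznitman showed that the logarithm of
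the probability of a slowdown has order $n^{d/(d+2)}$ under the annealed law and
$n/(\log n)^{2/d}$ under the quenched law. Matching constants have been available only for
$d=1$. We prove both large deviation principles for every $d\ge2$, together with a large
deviation principle and a law of large numbers for the volume of the trap. The constants come
from a shape optimization problem with a controlled drift, and they are strictly smaller than
those for killing obstacles.
\end{abstract}

\section{Introduction}
A ballistic random walk in random environment can be delayed by large pockets in which it
moves as a simple random walk. The order of the logarithm of the probability of such a delay
has been known since Sznitman's papers \cite{Szn99,Szn00}. This article determines the
constants, annealed and quenched, and the volume of the pocket that the walk uses.

Let us first describe the model. Let $d\ge2$. Under $\p$, the vectors
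$(\omega(y,e))_{|e|=1}$, $y\in\Z^d$, are i.i.d.\ probability vectors whose entries are at
least some $\kappa>0$. The quenched law $P_{x,\omega}$ is that of the Markov chain $X$ which
starts at $x$ and steps from $y$ to $y+e$ with probability $\omega(y,e)$. The annealed law is
$P_0=\p\otimes P_{0,\omega}$. A site $y$ is \emph{neutral} if $\omega(y,\cdot)\equiv1/2d$ and
\emph{biased} otherwise. We write $\cN$ for the set of neutral sites and
$D_\omega(y)=\sum_e\omega(y,e)e$ for the local drift. We assume throughout that, for some
$\nu\in(0,\infty)$, $\delta\in(0,1)$ and unit vector $\ell\in\R^d$,
\begin{equation}\label{model}
\p(0\in\cN)=e^{-\nu},\qquad D_\omega(0)\cdot\ell\ge\delta\quad\text{a.s.\ on }\{0\notin\cN\}.
\end{equation}
By \cite{SZ99}, $X_n/n$ converges $P_0$-a.s.\ to a deterministic $v$ with $v\cdot\ell>0$. We
set $\alpha=d/(d+2)$.

For $d=1$, the orders of the slowdown probabilities were found by Dembo, Peres and Zeitouni
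\cite{DPZ96} and by Gantert and Zeitouni \cite{GZ98}. The constants were then identified by
Pisztora, Povel and Zeitouni \cite{PPZ99} in the annealed case and by Pisztora and Povel
\cite{PP99} in the quenched case. In higher dimensions the walk is in general not reversible,
and the following is known.

\begin{thm}\label{T1}(Sznitman \cite{Szn99,Szn00})
Let $0<t<1$. The quantities
\[
-n^{-\alpha}\log P_0(X_n\cdot\ell\le tn\,v\cdot\ell)\quad\text{and}\quad
-\frac{(\log n)^{2/d}}{n}\log P_{0,\omega}(X_n\cdot\ell\le tn\,v\cdot\ell)
\]
stay bounded away from $0$ and $\infty$ as $n\to\infty$, the second one $\p$-a.s.
\end{thm}

\noindent
To our knowledge it has remained open whether these quantities converge when $d\ge2$. The
later advances on slowdown by Berger \cite{Ber12} and Peretz \cite{Per22} concern plain
nestling walks, whose traps and scales are different.

The exponents in Theorem \ref{T1} are those of Brownian motion among killing obstacles
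\cite{DV75,Szn98}, where the optimal clearing is a ball. However, biased sites do not kill.
On the upstream side of a pocket they push the walk back in. Moreover, $O(R^{d-1})$ well
placed biased sites can create a macroscopic drift inside a pocket of diameter $R$, and they
cost nothing on the scale $R^d$. The variational problem has to include this drift.

Let $K$ be the support of the law of $D_\omega(0)$ given $0\notin\cN$, and let $\Gamma$ be the
convex cone generated by $K$. It is closed, and $z\cdot\ell\ge\delta|z|$ for $z\in\Gamma$. By
a \emph{domain} we mean a bounded connected open subset of $\R^d$ with smooth boundary. For a
domain $U$ and $b\in C_c^\infty(\R^d;\Gamma)$, let $\lambda(U,b)$ be the principal Dirichlet
eigenvalue of $-\frac1{2d}\Delta-b\cdot\nabla$ in $U$. We define
\begin{gather}
\Lambda=\inf_{U,b}|U|^{2/d}\lambda(U,b),\label{Lambda}\\
\chi(\nu)=\inf_{s>0}\{\nu s+\Lambda s^{-2/d}\}
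=\frac{d+2}{2}\,\nu^{\frac2{d+2}}\Bigl(\frac{2\Lambda}{d}\Bigr)^{\frac d{d+2}}.\label{chi}
\end{gather}
Here $|\cdot|$ is the Lebesgue measure, or the cardinality for subsets of $\Z^d$. Since
$\Gamma$ is a cone, scaling allows us to prescribe $|U|$ in \eqref{Lambda}. We shall see that
$0<\Lambda<\infty$.

Our main results are the following two theorems. They imply that both quantities in Theorem
\ref{T1} converge.

\begin{thm}\label{T2}
Under $P_0$, the sequence $X_n/n$ satisfies the large deviation principle with speed
$n^\alpha$ and rate function
\[
I_a(x)=\begin{cases}\chi(\nu)(1-t)^{\alpha}&\text{if }x=tv,\ 0\le t\le1,\\
\infty&\text{otherwise.}\end{cases}
\]
That is, for every Borel set $A\subset\R^d$, all limit points of
$n^{-\alpha}\log P_0(X_n/n\in A)$ lie between $-\inf_{A^\circ}I_a$ and
$-\inf_{\overline A}I_a$.
\end{thm}

\begin{thm}\label{T3}
For $\p$-a.e.\ $\omega$, under $P_{0,\omega}$ the sequence $X_n/n$ satisfies the large
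deviation principle with speed $n/(\log n)^{2/d}$ and rate function
\[
I_q(x)=\begin{cases}\Lambda(\nu/d)^{2/d}(1-t)&\text{if }x=tv,\ 0\le t\le1,\\
\infty&\text{otherwise.}\end{cases}
\]
\end{thm}

\noindent{\bf Remark.} The constants depend on $\p$ only through $\nu$ and $\Gamma$. With
$d=1$ and $\Lambda=\pi^2/8$, the formulas become those of \cite{PPZ99,PP99}. For $d\ge2$ we do
not have a closed form for $\Lambda$, but we prove
\begin{equation}\label{bounds}
0<\Lambda\le\vartheta^{2/d}\Lambda_0 .
\end{equation}
Here $\Lambda_0=|B|^{2/d}\lambda(B,0)$, with $B$ a ball, is the constant for killing
obstacles, and $\vartheta\in(0,\frac12]$ is the fraction of the unit ball that lies in the
dual cone $\Gamma^*=\{y:y\cdot z\ge0\text{ for all }z\in\Gamma\}$.\\

The next result concerns the size of the trap. For Brownian motion among Poissonian obstacles,
Fukushima \cite{Fuk07} observed that an exponential moment of the volume of the Wiener sausage
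can be estimated by a survival probability at another intensity. For negative exponents this
amounts to adding an independent cloud of obstacles. The typical volume is then the derivative
of the free energy in the intensity. This idea suits our problem because it requires no
knowledge of an optimal shape, and we prove our annealed upper bound (Proposition \ref{P4})
with the intensity as a free parameter. Fix $\gamma\in(1,2)$, and let $W_n$ be the set of
sites visited at least $n^{\gamma/(d+2)}$ times before time $n$.

\begin{thm}\label{T4}
As $n\to\infty$ through even integers,
\begin{equation}\label{return}
P_0(X_n=0)=\exp\{-\chi(\nu)n^\alpha(1+o(1))\}.
\end{equation}
Under $P_0(\,\cdot\,|X_n=0)$, the sequence $n^{-\alpha}|W_n|$ satisfies the large deviation
principle on $[0,\infty)$ with speed $n^\alpha$ and rate function
$I(s)=\nu s+\Lambda s^{-2/d}-\chi(\nu)$.
\end{thm}

\begin{cor}
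Under $P_0(\,\cdot\,|X_n=0)$, the sequence $n^{-\alpha}|W_n|$ converges in probability to
$\chi'(\nu)=(2\Lambda/d\nu)^\alpha$.
\end{cor}
\begin{proof}
The function $I$ is strictly convex and vanishes at its minimum point $\chi'(\nu)$.
\end{proof}

The article is organized as follows. In Section 2 we build pockets with a prescribed drift and
obtain the lower estimates. Section 3 contains the upper estimates. As in the work of Donsker
and Varadhan \cite{DV75,DV76}, we study the occupation measure of the conditioned walk, and we
show that it concentrates on an almost neutral set. The main difficulty is that this set may
be very rough and that symmetrization is not available. Section 3.1 resolves this with a
Faber--Krahn type inequality which is stable uniformly over all sets of given volume. Theorem
\ref{T4} is proved in Section 4. Theorem \ref{T1} is not used in the proofs.

\section{Lower estimates}
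We begin with the known facts that we use. Constants $c,C$ may change from line to line and
may depend on fixed parameters, but not on $n$, $R$, $\omega$ or the starting point. We only
consider environments with entries at least $\kappa$ whose biased sites have drifts in $K$.

Under \eqref{model}, Kalikow's condition holds in the direction $\ell$, and hence so does
condition (T). This gives the following regeneration structure \cite{SZ99,Szn00,Szn01}. There
are random times $0=\tau_0<\tau_1<\cdots$ such that
$X_j\cdot\ell<X_{\tau_i}\cdot\ell\le X_k\cdot\ell$ whenever $j<\tau_i\le k$. The $i$-th
\emph{block} consists of the path on $[\tau_{i-1},\tau_i]$ and the environment in the slab
$\{X_{\tau_{i-1}}\cdot\ell\le y\cdot\ell<X_{\tau_i}\cdot\ell\}$, both shifted by
$-X_{\tau_{i-1}}$. For $i=1$ the lower constraint on $y\cdot\ell$ is dropped. Under $P_0$ the
blocks are independent. For $i\ge2$, each has the law of the first block, restricted to
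$\{y\cdot\ell\ge0\}$ and conditioned on the event $\{X_k\cdot\ell\ge0\text{ for all }k\}$,
which has positive probability. Moreover, $\bar\tau=E_0[\tau_2-\tau_1]$ is finite,
$E_0[X_{\tau_2}-X_{\tau_1}]=\bar\tau v$, and
\begin{equation}\label{radius}
P_0\Bigl(\max_{k\le\tau_1}|X_k|_1>a\Bigr)\le Ce^{-ca}\qquad(a\ge0).
\end{equation}

Put $\mathcal L_\omega f(y)=\sum_e\omega(y,e)(f(y+e)-f(y))$, and let $\mathcal L$ be this
operator when all sites are neutral. Let $p_t$ be the kernel of $T_t=e^{t\mathcal L}$. With
$a=\sqrt{1+t}$, we have the standard bounds
\begin{equation}\label{heat}
p_t(z)\le\frac{Ca}{(a+|z|)^{d+1}},\qquad |p_t(z+e)-p_t(z)|\le\frac{C}{(a+|z|)^{d+1}},
\end{equation}
and $p_t(z)\ge ct^{-d/2}$ when $t\ge1$ and $|z|_\infty\le\sqrt t$.

\begin{prop}\label{P1}
Let $U\ni0$ be a domain and $b\in C_c^\infty(\R^d;\Gamma)$. There are events $\cP_R$,
depending only on the environment in $RU$, with $\log\p(\cP_R)=-\nu|U|R^d+o(R^d)$ and the
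following property. For each $\epsilon>0$ there is $c>0$ such that, for large $R$, all
$\omega\in\cP_R$ and all $n$,
\[
P_{0,\omega}(X_k\in RU\text{ for all }k\le n)\ge c\exp\{-(\lambda(U,b)+\epsilon)n/R^2\}.
\]
\end{prop}
\begin{proof}
Tile $\Z^d$ by cubes $Q$ of side $l=\lfloor R^{3/4}\rfloor$, and pick $y_Q\in Q$. By
Carath\'eodory's theorem, $b(y_Q/R)=\sum_{i\le d}a_iz_i$ with $z_i\in K$ and $a_i\ge0$, and
then $\sum a_i\le\|b\|_\infty/\delta$. Let $w=\lfloor c_0R^{1/d}\rfloor$. For each $i$, assign
the vector $z_i$ to $\lfloor a_il^d/R\rfloor$ sites of $Q\cap w\Z^d$, using each site at most
once. This is possible if $c_0$ is small. We call these sites \emph{defects}. There are
$O(R^{d-1})$ of them.

Since $K$ is compact, we can let $\epsilon_R\to0$ so slowly that
$\p(0\notin\cN,|D_\omega(0)-z|\le\epsilon_R)\ge1/R$ for all $z\in K$. Let $\cP_R$ be the event
that every defect in $RU$ is biased, with drift within $\epsilon_R$ of its assigned vector,
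and that all other sites of $RU$ are neutral. It has the stated probability. The environment
outside $RU$ is irrelevant, so we may assume that this description holds on all of $\Z^d$.

We claim that $X_{\lfloor R^2\cdot\rfloor}/R$ converges in law to the diffusion $Y$ with
generator $\frac1{2d}\Delta+b\cdot\nabla$, along any sequence of such environments and any
convergent sequence of rescaled starting points. Set $g(y)=R^{-1}D_\omega(y)-R^{-2}b(y/R)$.
Uniformly in $Q$,
\[
|g|\le R^{-1}1_{w\Z^d}+CR^{-2},\qquad\sum_Q|g|\le Cl^dR^{-2},\qquad
\Bigl|\sum_Qg\Bigr|=o(l^dR^{-2}).
\]
Let $t=R^{7/4}$, $G=\int_0^tp_s\,ds$ and $f=G*g$, so that $\mathcal Lf=T_tg-g$. Since
$l=o(\sqrt t)$, summing cube by cube and using \eqref{heat} gives
$\|T_tg\|_\infty=o(R^{-2})$. Also
\[
\|f\|_\infty\le C\int_0^t\bigl(R^{-1}(1+s)^{-d/2}+R^{-2}\bigr)ds=o(1).
\]
At a defect $y$ we have
\[
(\mathcal L_\omega-\mathcal L)f(y)=\sum_zg(y-z)\sum_e\Bigl(\omega(y,e)-\frac1{2d}\Bigr)
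\bigl(G(z+e)-G(z)\bigr).
\]
The term $z=0$ vanishes, because $G(e)$ does not depend on $e$. For $z\ne0$, \eqref{heat}
bounds the increments of $G$ by $C\min(|z|^{1-d},t|z|^{-d-1})$. The sum of this bound is at
most $C\sqrt t$ over $\Z^d\setminus\{0\}$, and at most $Cw^{-d}\sqrt t$ over
$w\Z^d\setminus\{0\}$. So the last display is $O(\sqrt t/R^2)=o(1/R)$, and
\[
\mathcal L_\omega f=-g+o(R^{-2})+o(R^{-1})1_{\cN^c}.
\]

Fix $T$. Let $A_n$ be the number of visits to defects before time $n$, and let
$S_n=\sum_{k<n}g(X_k)$. Uniformly in $x$ and $n\le TR^2$, we obtain
$E_{x,\omega}S_n=o(1)(1+E_{x,\omega}A_n/R)$. Since
$S_n\cdot\ell\ge\delta A_n/R-T\|b\|_\infty$, it follows that $E_{x,\omega}A_n\le CR$ and
$E_{x,\omega}S_n=o(1)$. The Markov property now gives
\[
E_{x,\omega}|S_n|^2\le E_{x,\omega}\Bigl[\sum_{k<n}|g(X_k)|\Bigr]
\Bigl(\|g\|_\infty+2\sup_{y,\,k\le n}|E_{y,\omega}S_k|\Bigr)=o(1).
\]
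Because $|D_\omega|\le D_\omega\cdot\ell/\delta$, for $n_1\le n\le n_2$ we have
$|S_n-S_{n_1}|\le C|S_{n_2}-S_{n_1}|+C(n_2-n_1)/R^2$. Hence $\max_{n\le TR^2}|S_n|\to0$ in
probability.

The martingale $M_n=X_n-X_0-\sum_{k<n}D_\omega(X_k)$ has bounded increments and predictable
covariance $(n/d)I+O(A_n)$. After rescaling, it therefore converges to Brownian motion with
covariance $I/d$. Since
\[
R^{-1}X_n=R^{-1}X_0+R^{-1}M_n+R^{-2}\sum_{k<n}b(X_k/R)+S_n,
\]
the claim follows from Gronwall's inequality.

Let $B$ be an open ball around $0$ with $\overline B\subset U$, and let $\phi>0$ be the
principal eigenfunction. By Hopf's lemma, the probability that $Y$ started at $y$ stays in $U$
up to time $1$ and ends in $B$ is at least $c\phi(y)$. So, from any point of $\overline B$,
the same event with time $T$ has probability at least $ce^{-\lambda(U,b)T}$. Fix $T$ such that
this exceeds $2e^{-(\lambda(U,b)+\epsilon)T}$. The event is open. By the claim, for large $R$,
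the walk started anywhere in $RB$ stays in $RU$ for $\lceil TR^2\rceil$ steps and ends in $RB$
with probability at least $e^{-(\lambda(U,b)+\epsilon)T}$. Iterating this bound finishes the
proof.
\end{proof}

\begin{proof}[Proof of the lower estimates in Theorems \ref{T2} and \ref{T3}]
It suffices to bound the probability of $\{|X_n-tnv|\le2\epsilon n\}$ from below for
$0\le t<1$. The case $t=1$ is the law of large numbers. Let $n_1=\lfloor(1-t)n\rfloor$.

In the annealed case take $R=n_1^{1/(d+2)}$. Choose a site $z$ with $|z|\le CR$ such that the
half-space $\{y\cdot\ell\ge z\cdot\ell\}$ misses $RU$. We require that $\cP_R$ occurs and that
the walk stays in $RU$ until time $n_1$. We then force it along a shortest path to $z$, which
has probability at least $\kappa^{CR}$. Finally, we require that it stays in the half-space,
and that $k$ steps later it is within $\epsilon n$ of $z+kv$ for every $k\le n$. The quenched
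probability of this last requirement is independent of $\cP_R$, and its mean is bounded away
from zero. The total probability is at least
$\exp\{-(\nu|U|+\lambda(U,b)+o(1))R^d\}$. Optimizing over $(U,b)$ gives the rate
$\chi(\nu)(1-t)^\alpha$.

In the quenched case take $R=(\log n)^{1/d}$, and take $(U,b)$ and $a<1$ with $\nu|U|<ad$.
There are at least $cn^{ad}/R^d$ disjoint lattice translates of $RU$ within distance $n^a$ of
the origin. Each carries the translated event $\cP_R$ with probability $n^{-\nu|U|+o(1)}$. By
the Borel--Cantelli lemma, a.s.\ at least one of them does so for every large $n$. We force
the walk to go there, let it stay for $n_1$ steps, and force it back to the origin. After that
it obeys the law of large numbers with quenched probability tending to one. The forced steps
have probability at least $\kappa^{Cn^a}=e^{-o(n/R^2)}$. We obtain the rate
$\lambda(U,b)(1-t)$, and its infimum under the constraint $\nu|U|<d$ is $I_q(tv)$.
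\end{proof}

We record one more consequence. Let $n=R^{d+2}$ be even. Let $\mathcal A_n$ be the event that
the walk stays in $RU$ until time $n-2\lceil CR\rceil$ and that $X_n=0$, with $C$ large. By
Proposition \ref{P1} and ellipticity,
\begin{equation}\label{bridge}
P_{0,\omega}(\mathcal A_n)\ge\exp\{-(\lambda(U,b)+o(1))R^d\}\quad\text{uniformly on }\cP_R.
\end{equation}
This proves the lower bound in \eqref{return}.

\section{Upper estimates}
We first prove an inequality in the continuum. We then construct the pocket, bound the
probability of remaining in it, and deduce the upper estimates by regeneration.

\subsection{A stable Faber--Krahn type inequality}
For a function $\rho\ge0$ and a vector field $j$, set
\[
\cE(\rho,j)=\frac d2\int\frac{|j|^2}{\rho}\in[0,\infty],
\]
with $0/0=0$. This functional is homogeneous and subadditive, and mollification does not
increase it.

\begin{Def}
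A \emph{flow} is a triple $(\rho,j,m)$, where $0\le\rho\in C_c^\infty(\R^d)$, $\int\rho>0$,
$\cE(\rho,j)<\infty$ and $m\in C_c^\infty(\R^d;\Gamma)$, such that
\begin{equation}\label{flow}
\int\Bigl(\frac1{2d}\rho\,\Delta\varphi+(j+m)\cdot\nabla\varphi\Bigr)=0
\quad\text{for all }\varphi\in C^\infty(\R^d).
\end{equation}
\end{Def}

\noindent
One should think of $\rho$ as an occupation density, of $j$ as the current that the walk pays
for, and of $m$ as the current supplied by the biased sites. Note that \eqref{flow} is
preserved when we add $(\rho',\nabla\rho'/2d,0)$ with $0\le\rho'\in C_c^\infty$. Note also
that every compact set lies in a domain of almost the same volume, since components can be
joined by thin tubes.

The first lemma is the easy half of the variational formula in \cite{DV76}.

\begin{lem}\label{L1}
Let $(\rho,j,m)$ be a flow and let $U$ be a domain containing $\supp\rho\cup\supp m$. Let
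$0\le V\in C^\infty(\R^d)$, $a\ge0$ and $\epsilon>0$. There is $b\in C_c^\infty(U;\Gamma)$
such that the principal Dirichlet eigenvalue $\lambda_0>0$ of
$-\frac1{2d}\Delta-b\cdot\nabla+V+a\,b\cdot\ell$ in $U$ satisfies
\[
\lambda_0\int\rho\le\cE(\rho,j)+\int V\rho+a\int m\cdot\ell+\epsilon.
\]
In particular, $\Lambda\int\rho\le|\supp\rho\cup\supp m|^{2/d}\,\cE(\rho,j)$.
\end{lem}
\begin{proof}
Take $\psi\in C_c^\infty(U)$ equal to $1$ near $\supp m$, and add a small multiple of
$(\psi^2,\nabla\psi^2/2d,0)$ to the flow. This increases $\cE(\rho,j)+\int V\rho$ by at most
$\epsilon$, and it makes $b=m/\rho$ smooth. Let $e^u$ be the principal eigenfunction. Then
\[
\lambda_0=-\tfrac1{2d}(\Delta u+|\nabla u|^2)-b\cdot\nabla u+V+a\,b\cdot\ell.
\]
Integrate against $\rho$, apply \eqref{flow} to $u$, and use
$j\cdot\nabla u-\rho|\nabla u|^2/2d\le d|j|^2/2\rho$.
\end{proof}

This gives the upper bound in \eqref{bounds}. Let $\phi$ be the principal Dirichlet
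eigenfunction of the Laplacian in the unit ball, extended by zero. Mollify
\[
\rho=\phi^21_{\Gamma^*},\qquad j=\tfrac1{2d}1_{\Gamma^*}\nabla\phi^2,\qquad
m=\tfrac1{2d}\phi^2\nabla1_{\Gamma^*}.
\]
The inner normals of $\Gamma^*$ lie in $\Gamma$, so the result is a flow. Since $\phi$ is
radial, $\cE/\int\rho$ is at most the eigenvalue of the unit ball. The volume of the supports
tends to $\vartheta$ times that of the ball.

Let $\cU$ be the convex cone of all $u\in C^\infty(\R^d)$ with $z\cdot\nabla u\le0$ for every
$z\in\Gamma$. The proof of the next lemma shows that transport along $\Gamma$ needs no volume.

\begin{lem}\label{L2}
Let $S\subset\R^d$ be compact and $\lambda>0$. Suppose that
\[
\max_S\tfrac1{2d}(\Delta u+|\nabla u|^2)\ge-\lambda\quad\text{for every }u\in\cU.
\]
Then $\Lambda\le\lambda|S|^{2/d}$.
\end{lem}
\begin{proof}
The expression is convex in $u$. By the minimax theorem \cite{Sio58}, there is a probability
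measure $\mu$ on $S$ with $\frac1{2d}\int(\Delta u+|\nabla u|^2)d\mu\ge-\lambda$ for all
$u\in\cU$. Optimizing over positive multiples of $u$ gives
\[
\tfrac1{2d}\int\Delta u\,d\mu\ge-\sqrt{2\lambda/d}\;\|\nabla u\|_{L^2(\mu)}.
\]
We apply the minimax theorem again, now on a weakly compact ball of $L^2(\mu;\R^d)$. It yields
a vector field $a$ such that
\[
\frac d2\int|a|^2d\mu\le\lambda,\qquad
\int\bigl(\tfrac1{2d}\Delta u+a\cdot\nabla u\bigr)d\mu\ge0\quad(u\in\cU).
\]

Fix $\epsilon>0$. Choose a domain $U_0\supset S$ and $\psi\in C_c^\infty$ with $\psi=1$ on
$U_0$ and $|\supp\psi|\le|S|+\epsilon$. Let $k$ be an even smooth probability density with
$S+\supp k+\supp k\subset U_0$, and put
\[
g=\tfrac1{2d}\Delta(\mu*k)-\operatorname{div}((a\mu)*k).
\]
Then $\int g=0$ and $\int gu\ge0$ for $u\in\cU$. By mollification, this inequality extends to
bounded measurable $u$ that are nonincreasing along $\Gamma$. Thus $g^+$ is stochastically
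smaller than $g^-$ for the closed partial order defined by $\Gamma$. By Strassen's theorem
\cite{Str65}, there is a measure $\pi$ with marginals $g^+$ and $g^-$ which is supported on
$\{(x,y):y-x\in\Gamma\}$.

Put $\rho_1=\mu*k*k$ and $j_1=(a\mu)*k*k$. Then $\int\rho_1=1$, $\cE(\rho_1,j_1)\le\lambda$,
and
\begin{equation}\label{jumps}
\int\bigl(\tfrac1{2d}\rho_1\Delta\varphi+j_1\cdot\nabla\varphi+G\varphi\bigr)=0,\qquad
G=\int\bigl(k(\cdot-y)-k(\cdot-x)\bigr)\,d\pi.
\end{equation}
For $F\in L^2(U_0)$ of mean zero, let
$\|F\|_*=\sup\{\int F\varphi:\|\nabla\varphi\|_{L^2(U_0)}\le1\}$. By the Poincar\'e inequality
and Rellich's theorem, weak convergence of a sequence in $L^2(U_0)$ implies convergence in
this norm. We approximate $G$ in this norm in two steps.

First replace $\pi$ by a finite sum $\sum c_i\delta_{(x_i,y_i)}$, with $c_i>0$ and
$(x_i,y_i)\in\supp\pi$. Next choose unit vectors $n_i\perp y_i-x_i$, and a smooth $1$-periodic
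function $w\ge0$ of mean one supported in $\Z+[0,\epsilon']$. As $N\to\infty$, the functions
$k_i(z)=k(z)w(Nn_i\cdot z)$ converge weakly in $L^2$ to $k$. Set
\[
G'=\sum_ic_i\bigl(k_i(\cdot-y_i)-k_i(\cdot-x_i)\bigr),
\]
\[
m(z)=\sum_ic_i(y_i-x_i)\int_0^1k_i\bigl(z-x_i-t(y_i-x_i)\bigr)dt.
\]
Then $m$ is smooth and $\Gamma$-valued, and $\int G'\varphi=\int m\cdot\nabla\varphi$. The
$i$-th term of $m$ is supported in the convex hull of $U_0$ and in
$\{z:Nn_i\cdot(z-x_i)\in\Z+[0,\epsilon']\}$. We choose the finite sum first, then $\epsilon'$,
and then $N$. In this way $|\supp m|\le\epsilon$, and $\|G-G'\|_*\le\theta$ for any prescribed
$\theta>0$.

By the Riesz theorem, $\int(G-G')\varphi=\int j_2\cdot\nabla\varphi$ for a field $j_2$ which
vanishes outside $U_0$ and has $\|j_2\|_{L^2}\le\theta$. By \eqref{jumps},
\[
\bigl(\rho_1+\theta\psi^2,\ j_1+j_2+\theta\nabla\psi^2/2d,\ m\bigr)
\]
is a flow. Its mass is at least one, and its supports have volume at most $|S|+2\epsilon$. Its
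energy is at most $\lambda+C\theta$, where $C$ depends only on $d$ and $\psi$. Apply Lemma
\ref{L1}, and let $\theta\to0$ and then $\epsilon\to0$.
\end{proof}

We come to the main analytic estimate. It is essential that $\epsilon_0$ does not depend on
the set $A$. The proof uses sup-convolution, as in Jensen \cite{Jen88}, and the Jacobian
estimate for sliding paraboloids from the Alexandrov--Bakelman--Pucci method, in the form used
by Savin \cite{Sav07}.

\begin{prop}\label{P2}
Let $s>0$ and $0<\lambda<\Lambda s^{-2/d}$. There is $\epsilon_0>0$ with the following
property. If $(\rho,j,m)$ is a flow and $\int_{A^c}\rho\le\epsilon_0\int\rho$ for some Borel
set $A$ with $|A|\le s$, then $\cE(\rho,j)>\lambda\int\rho$.
\end{prop}
\begin{proof}
In this proof $C$ depends only on $d,\delta,s,\lambda$. Let $\epsilon>0$ be small. Let $J$ be
a large integer, to be chosen in terms of $\epsilon,d,\delta,s,\lambda$ only. Put
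$M=\epsilon^{-J-1}$ and $\epsilon_0=\epsilon/M$. Suppose that the hypothesis holds, with
$\int\rho=1$, but that $\cE(\rho,j)\le\lambda$.

\emph{Step 1: a soft obstacle.} Take a compact $A'\subset A$ with
$\int_{\R^d\setminus A'}\rho\le2\epsilon_0$. Take a smooth $V$ with $0\le V\le M$, $V=0$ on
$A'$ and $|\{V<M\}|\le s+\epsilon$. Then $\int V\rho\le2\epsilon$. Taking
$\varphi(x)=x\cdot\ell$ in \eqref{flow} gives $\int m\cdot\ell\le\int|j|\le C$. Lemma \ref{L1}
with $a=\epsilon$ provides a ball $U$, a field $b$, a number $0<\lambda_0\le\lambda+C\epsilon$
and a function $f$ such that
\[
\tfrac1{2d}\Delta f=(V-\lambda_0)f+\epsilon(b\cdot\ell)f-b\cdot\nabla f.
\]
Here $f$ is positive in $U$, vanishes on $\partial U$, and has maximum $1$.

\emph{Step 2: the contact set.} Consider the compact set
\[
\cC=\{y\in U:\ f\ge\epsilon^J,\ \ b\cdot\nabla f\le\epsilon(b\cdot\ell)f,\ \
\nabla^2f\le\epsilon^{-1}I\}.
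\]
On $\cC$ we have
\begin{equation}\label{contact}
\frac1{2\epsilon}\ge\frac1{2d}\Delta f\ge(V-\lambda_0)f\ge-\lambda_0f.
\end{equation}
Hence $V\le\lambda_0+M/2<M$ on $\cC$, and so $|\cC|\le s+\epsilon$.

Let $\Phi(y)=y-\epsilon\nabla f(y)$. On $\cC$, the matrix $I-\epsilon\nabla^2f$ is nonnegative
definite, and its trace is at most $d(1+2\epsilon\lambda_0)$ by \eqref{contact}. Its
determinant is therefore at most $(1+2\epsilon\lambda_0)^d$. By the area formula,
$|\Phi(\cC')|\le(1+C\epsilon)|\cC'|$ for every compact $\cC'\subset\cC$. In particular, the
compact set $S=\Phi(\cC)$ satisfies $|S|\le s+C\epsilon$.

\emph{Step 3: a barrier.} For some $\theta\in\{\epsilon,\epsilon^2,\dots,\epsilon^J\}$, the
set $\cC'=\cC\cap\{\theta\le f\le\theta/\epsilon\}$ has volume at most $C/J$. Take
$\zeta\in C_c^\infty$ with $0\le\zeta\le1$, $\zeta=1$ on $\Phi(\cC')$ and $\int\zeta\le C/J$.
With $H_t=e^{t\Delta/2d}$, put
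\[
w=1+(3\lambda_0+1)\int_0^1H_t\zeta\,dt.
\]
Then $\frac1{2d}\Delta w=(3\lambda_0+1)(H_1\zeta-\zeta)$. Both $H_t\zeta$ and
$\sqrt t\,|\nabla H_t\zeta|$ are at most $C\min(1,t^{-d/2}/J)$. We can therefore choose $J$ so
large that
\begin{equation}\label{barrier}
1\le w\le2,\qquad|\nabla w|\le\epsilon\delta,\qquad\tfrac1{2d}\Delta w\le1,
\end{equation}
and $\frac1{2d}\Delta w\le-3\lambda_0$ on $\Phi(\cC')$.

\emph{Step 4: comparison.} Let $u\in\cU$. For $a\ge0$ consider the function
\[
f(y)-\frac{|x-y|^2}{2\epsilon}-ae^{u(x)}-\theta w(x),\qquad(x,y)\in\R^d\times\overline U.
\]
It is negative outside a fixed compact set. Its maximum is positive for $a=0$ and negative for
large $a$. Fix $a>0$ for which the maximum is zero, and a maximum point $(x,y)$. Then
$f(y)\ge\theta$, so $y\in U$. With $G=ae^u+\theta w$ we have
\[
\nabla f(y)=\frac{y-x}{\epsilon}=\nabla G(x),\qquad\nabla^2f(y)\le\epsilon^{-1}I,\qquad
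\Delta f(y)\le\Delta G(x).
\]
The last inequality comes from translating $x$ and $y$ together. Since $u\in\cU$,
\[
b(y)\cdot\nabla f(y)\le\theta\epsilon\delta|b(y)|\le\epsilon(b(y)\cdot\ell)f(y).
\]
Thus $y\in\cC$ and $x=\Phi(y)\in S$.

From now on $u$, $w$ and $G$ are evaluated at $x$. Put $g=ae^u\in(0,1]$ and
$Z=g(1+\epsilon|\nabla u|^2)$. By \eqref{barrier},
$f(y)=G+\frac\epsilon2|\nabla G|^2\le Z+3\theta$. Together with \eqref{contact}, this gives
\[
\frac g{2d}(\Delta u+|\nabla u|^2)\ge-\lambda_0Z-\theta\bigl(3\lambda_0+\tfrac1{2d}\Delta w\bigr).
\]
If $y\in\cC'$, the last bracket is nonpositive. Otherwise $f(y)>\theta/\epsilon$, so
$\theta\le2\epsilon Z$, and the bracket is at most $C$. In both cases the right side is at
least $-(\lambda+C\epsilon)Z$. Dividing by $g$, we get
\[
\tfrac1{2d}\bigl(\Delta u+(1+C\epsilon)|\nabla u|^2\bigr)\ge-(\lambda+C\epsilon)
\quad\text{at }x.
\]
Applying this to $u/(1+C\epsilon)$, we see that $S$ satisfies the hypothesis of Lemma \ref{L2}
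with $(1+C\epsilon)(\lambda+C\epsilon)$ in place of $\lambda$. Hence
$\Lambda\le(\lambda+C\epsilon)(s+C\epsilon)^{2/d}$, which is false for small $\epsilon$.
\end{proof}

\subsection{Construction of the pocket}
Write $L_n(A)=|\{k<n:X_k\in A\}|$. Fix $\omega$, $x$, $n\ge1$, and an event
$E\in\sigma(X_0,\dots,X_n)$ of positive probability. Let $Q=P_{x,\omega}(\,\cdot\,|E)$, and
define $\mu$ and $q$ by
\[
\mu(y)=\frac1nE^QL_n(\{y\}),\qquad\mu(y)q(y,e)=\frac1n\sum_{k<n}Q(X_k=y,\,X_{k+1}=y+e).
\]
We also put
\[
H=-\frac1n\log P_{x,\omega}(E),\qquad\varrho=\sqrt{2H}+\frac1nE^Q|X_n-x|_1.
\]
The relative entropy of $Q$ with respect to $P_{x,\omega}$ is $nH$. The chain rule, convexity
and Pinsker's inequality give
\begin{equation}\label{entropy}
\frac12\sum_y\mu(y)\|q(y,\cdot)-\omega(y,\cdot)\|_1^2
\le\sum_{y,e}\mu(y)q(y,e)\log\frac{q(y,e)}{\omega(y,e)}\le H.
\end{equation}
For every function $f$, telescoping gives
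\begin{equation}\label{telescope}
\sum_{y,e}\mu(y)q(y,e)\bigl(f(y+e)-f(y)\bigr)=\frac1nE^Q[f(X_n)-f(x)].
\end{equation}

\begin{lem}\label{L3}
We have $\mu(\cN^c)\le\varrho/\delta$. Moreover, $\|T_t\mu-\mu\|_1\le C\varrho\sqrt t$ for all
$t>0$, where $C=C(d,\delta)$.
\end{lem}
\begin{proof}
Suppose that $f$ changes by at most $1$ along each edge. By \eqref{entropy} and
\eqref{telescope}, $|\sum\mu\,\mathcal L_\omega f|\le\varrho$. The choice $f(y)=y\cdot\ell$
gives the first assertion. It follows that $|\sum\mu\,\mathcal Lf|\le(1+2/\delta)\varrho$.

Now let $|g|\le1$ and $f=\int_0^tT_sg\,ds$. Then $\mathcal Lf=T_tg-g$, and by \eqref{heat} the
function $f$ changes by at most $C\sqrt t$ along each edge. The second assertion follows.
\end{proof}

We can now finish the proof of \eqref{bounds}. Take $\omega\in\cP_R$, and let $E$ be the event
in Proposition \ref{P1}. For large $R$ and then large $n$, we have
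$\varrho\le2\sqrt{\lambda(U,b)}/R$. The measure $\mu$ is supported in $RU$, whereas
$T_t\mu(RU)\le1/2$ for $\sqrt t=C(d)|U|^{1/d}R$. Lemma \ref{L3} gives
$|U|^{2/d}\lambda(U,b)\ge c(d,\delta)$. Thus $\Lambda>0$.

\begin{Def}
Given $R$ and $\eta\in(0,1)$, let $r=\lceil\log R\rceil$. For a finite set $F\subset\Z^d$, a
lattice cube of side $r$ is \emph{dense} if at least $(1-\eta)r^d$ of its sites belong to $F$.
The \emph{pocket} $\widehat F$ is the union of the dense cubes in a fixed tiling of $\Z^d$.
We write $\cV(F)$ for the largest cardinality of a disjoint union of dense cubes in arbitrary
position.
\end{Def}

\noindent
The functional $\cV$ is increasing and translation invariant, and $|\widehat F|\le\cV(F)$.
Outside $\widehat F$ we have $T_{r^2}1_{F^c}\ge c\eta$. Hence Lemma \ref{L3} implies
\begin{equation}\label{pocket}
\mu(\widehat F^c)\le C\eta^{-1}\bigl(\mu(\cN\setminus F)+\varrho r\bigr).
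\end{equation}

Call a random set $F$ a \emph{$\sigma$-set} if it lies in $[-R^{d+4},R^{d+4}]^d$ and contains
the sites independently, each with probability at most $e^{-\sigma}$.

\begin{lem}\label{L4}
Let $0<\sigma'<\sigma$. If $\eta$ is small enough, then for large $R$ every $\sigma$-set $F$
satisfies $\p(\cV(F)\ge a)\le e^{-\sigma'a}$ for all $a\ge0$.
\end{lem}
\begin{proof}
Fix $\sigma''\in(\sigma',\sigma)$. For small $\eta$, Chernoff's bound shows that a given cube
is dense with probability at most $e^{-\sigma''r^d}$. Since $d\ge2$, the number of cubes that
meet the box is $e^{O(\log R)}=e^{o(r^d)}$. Take a union bound over families of
$\lceil a/r^d\rceil$ disjoint cubes.
\end{proof}

\subsection{Control of the trapping probability}
Fix $\beta\in(0,1)$, and set
\[
E_n(F)=\bigl\{|X_n-X_0|_1\le nR^{-1-\beta},\ \ L_n(\cN\setminus F)\le nR^{-\beta}\bigr\}.
\]
The following estimate is deterministic, and it has no prefactor.

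\begin{prop}\label{P3}
Fix $\eta\in(0,1)$, $s>0$ and $0<\lambda<\Lambda s^{-2/d}$. For large $R$, for all $\omega$,
$x$, $n\ge1$ and all finite $F$ with $\cV(F)\le sR^d$,
\[
P_{x,\omega}(E_n(F))\le e^{-\lambda n/R^2}.
\]
\end{prop}
\begin{proof}
Suppose that this fails along a sequence $R\to\infty$. We use the notation of Section 3.2 with
$E=E_n(F)$. Then $H\le\lambda/R^2$ and $\varrho\le C/R$, and \eqref{pocket} gives
$\mu(\widehat F^c)=o(1)$. Fix $\lambda'\in(\lambda,\Lambda s^{-2/d})$, and let $\epsilon_0$ be
given by Proposition \ref{P2} for $s$ and $\lambda'$. We shall construct a flow that
contradicts that proposition.

Let $a(y)=\sum_e(q(y,e)-\omega(y,e))e$. By \eqref{entropy}, $\sum\mu|a|^2\le2\lambda/R^2$. Let
$\mathcal S$ be the set of neutral sites in $\supp\mu$ with $|a|\le R^{-1/2}$. Lemma \ref{L3}
and Chebyshev's inequality give $\mu(\mathcal S^c)\le C/R$. Hence
\begin{equation}\label{small}
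\sum_y\mu(y)\Bigl(R|a(y)|1_{\mathcal S^c}(y)+\bigl\|q(y,\cdot)-\tfrac1{2d}\bigr\|_1
+\frac1R\Bigr)=o(1).
\end{equation}
For $y\in\mathcal S$, the entropy inequality with the function $e\mapsto d\,a(y)\cdot e$ shows
that the relative entropy of $q(y,\cdot)$ is at least $\frac d2|a(y)|^2-C|a(y)|^4$. Therefore
\[
\frac d2R^2\sum_{y\in\mathcal S}\mu(y)|a(y)|^2\le\lambda+o(1).
\]

Let $h>0$ be small and independent of $R$. Let $k$ be an even smooth probability density
supported in $B(0,h)$, and write $k_y=k(\cdot-y/R)$. Put
\[
\rho=\sum_y\mu(y)k_y,\qquad j=R\sum_{y\in\mathcal S}\mu(y)a(y)k_y,\qquad
m=R\sum_y\mu(y)D_\omega(y)k_y.
\]
The sums are finite, $m$ is $\Gamma$-valued, $\int\rho=1$ and $\cE(\rho,j)\le\lambda+o(1)$.

The set $A=R^{-1}(\widehat F+[0,1)^d)$ has volume at most $s$. By Lemma \ref{L3} and
\eqref{heat} with $t=hR^2$, every lattice vector $z$ with $|z|\le2hR$ satisfies
\[
\|\mu(\cdot+z)-\mu\|_1\le C\varrho\sqrt t+C|z|/\sqrt t\le C\sqrt h.
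\]
Thus $\int_{A^c}\rho\le\mu(\widehat F^c)+C\sqrt h$. We fix $h$ so that this is at most
$\epsilon_0/2$ for large $R$.

It remains to correct the error in \eqref{flow}. Denote the left side of \eqref{flow} for this
triple by $\mathcal R(\varphi)$. Apply \eqref{telescope} to $f(y)=R^2(\varphi*k)(y/R)$ and
expand to second order. Within distance $1/R$ of $y/R$, the derivatives of $\varphi*k$ of
orders one, two and three are bounded by $C_h\int_{B(y/R,2h)}|\nabla\varphi|$. So the left
side of \eqref{telescope} differs from $\mathcal R(\varphi)$ by at most the sum of these
bounds, weighted by the terms of \eqref{small}.

On the right side of \eqref{telescope}, write $f(X_n)-f(x)$ as a sum of increments along a
shortest lattice path. This gives a bound of the same form, with total weight at most
$(R/n)E^Q|X_n-x|_1\le R^{-\beta}$.

Fix $\psi\in C_c^\infty$ equal to $1$ on $B(0,2h)$. We have shown that, for all $\varphi$,
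\[
|\mathcal R(\varphi)|\le\int|\nabla\varphi|\,\rho',\qquad\rho'=\sum_yc_y\psi^2(\cdot-y/R),
\]
where the sum is finite, the $c_y\ge0$ do not depend on $\varphi$, and $\sum c_y=o(1)$. By the
Hahn--Banach theorem, $\mathcal R(\varphi)=\int j'\cdot\nabla\varphi$ for some $j'$ with
$|j'|\le\rho'$. Hence
\[
\bigl(\rho+\rho',\ j-j'+\nabla\rho'/2d,\ m\bigr)
\]
is a flow. Both $\int\rho'$ and $\int|\nabla\rho'|^2/\rho'$ are at most $C_h\sum c_y=o(1)$. So
for large $R$ this flow has mass at least $1$, mass at most $\epsilon_0$ outside $A$, and
energy at most $\lambda'$. This contradicts Proposition \ref{P2}.
\end{proof}

We now average over $F$. As in \cite{Fuk07}, an exponential weight on the volume shifts the
intensity.

\begin{prop}\label{P4}
Let $0\le\theta<\sigma$, $\epsilon>0$ and $n=R^{d+2}$. If $\eta$ is small enough, then for
large $n$, every $\sigma$-set $F$ and every coupling of $F$ with an environment $\omega$,
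random or not,
\[
\E\bigl[e^{\theta\cV(F)}P_{0,\omega}(E_n(F))\bigr]\le
\exp\{-(\chi(\sigma-\theta)-\epsilon)R^d\}.
\]
\end{prop}
\begin{proof}
Take $\sigma'\in(\theta,\sigma)$, and take $\eta$ as in Lemma \ref{L4}. Let $h>0$ and
$s_i=ih$ for $0\le i\le N$. By Lemma \ref{L4} and Proposition \ref{P3}, for each $i<N$ the
event $\{s_i\le R^{-d}\cV(F)<s_{i+1}\}$ contributes at most
\[
\exp\bigl\{(\theta s_{i+1}-\sigma's_i-\Lambda s_{i+1}^{-2/d}+h)R^d\bigr\}
\le\exp\{-(\chi(\sigma'-\theta)-Ch)R^d\}.
\]
The event $\{\cV(F)\ge s_NR^d\}$ contributes at most $C\exp\{-(\sigma'-\theta)s_NR^d\}$.
Choose $\sigma'$ close to $\sigma$, then $h$ small, and then $N$ large.
\end{proof}

Take $\theta=0$, $\beta=1/2$ and $F=\cN\cap[-n,n]^d$. By \eqref{radius}, the event
$\{\tau_1>n\}\setminus E_n(F)$ has probability at most $Ce^{-cR^{d+1/2}}$. So Proposition
\ref{P4} bounds $P_0(\tau_1>n)$ from above. On the other hand, $X_n=0$ implies $\tau_1>n$.
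Together with the lower bound from Section 2, this proves \eqref{return} and
\begin{equation}\label{tail}
P_0(\tau_1>n)=\exp\{-\chi(\nu)n^\alpha(1+o(1))\}.
\end{equation}

\subsection{Proof of the upper estimates}
Fix $\epsilon>0$. By \eqref{radius} and Cram\'er's bounds, the following three statements hold
outside an event of probability $Ce^{-cn}$:
\begin{itemize}
\item the paths of the first $n+1$ blocks have diameter at most $\epsilon n$;
\item $|X_{\tau_k}-k\bar\tau v|\le\epsilon n$ for all $k\le n$;
\item at most $(1+\epsilon)n/\bar\tau$ blocks are completed by time $n$.
\end{itemize}
So $X_n/n$ lies outside any given neighborhood of the segment $[0,v]$ with exponentially small
annealed probability. By Markov's inequality and the Borel--Cantelli lemma, the same is a.s.\
true for the quenched probability. It therefore suffices to bound the probability of
\[
\mathcal B_n(t)=\{(X_n-X_0)\cdot\ell\le tn\,v\cdot\ell\},\qquad0\le t<1.
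\]

Let $k=\lceil(t+\epsilon)n/\bar\tau\rceil$. If $\tau_k\le n$, then
$X_n\cdot\ell\ge X_{\tau_k}\cdot\ell$. Hence
\begin{equation}\label{reduce}
P_0(\mathcal B_n(t),\,\tau_k\le n)\le Ce^{-cn}.
\end{equation}
Suppose that $\xi_i\in[0,\tau_i-\tau_{i-1}]$ is a function of the $i$-th block. Suppose also
that $\theta=\theta_n>0$ tends to $0$ and that $E_0[\xi_i^2e^{\theta\xi_i}]\le C$. Then
$E_0e^{\theta\xi_1}\le1+C\theta$, and $E_0e^{\theta\xi_i}\le1+\theta\bar\tau+C\theta^2$ for
$i\ge2$. By Chebyshev's inequality,
\begin{equation}\label{cheb}
P_0(\xi_1+\dots+\xi_k\ge n)\le\exp\{-\theta n(1-t-\epsilon-o(1))\}.
\end{equation}
The two theorems follow from two choices of $\xi_i$.

\begin{proof}[Proof of the upper estimate in Theorem \ref{T2}]
Let $0<\chi_0<\chi(\nu)$, and suppose that $a=(1-t-\epsilon)n$ is positive. Take
$\theta=\chi_0a^{\alpha-1}$ and $\xi_i=(\tau_i-\tau_{i-1})1_{\{\tau_i-\tau_{i-1}\le a\}}$.
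Since $\theta\xi_i\le\chi_0\xi_i^\alpha$, the moment condition follows from \eqref{tail}. If
$\tau_k>n$, then either one of the first $k$ blocks lasts longer than $a$, or
$\sum_{i\le k}\xi_i\ge n$. By \eqref{tail}, \eqref{reduce} and \eqref{cheb},
\[
P_0(\mathcal B_n(t))\le\exp\{-\chi_0a^\alpha(1-o(1))\}.
\]
Let $\chi_0\uparrow\chi(\nu)$ and $\epsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of the upper estimate in Theorem \ref{T3}]
Let $0<\lambda<\Lambda(\nu/d)^{2/d}$. Choose $s>d/\nu$ and $\lambda'$ with
$\lambda<\lambda'<\Lambda s^{-2/d}$. Let $N$ run through the powers of $2$, and set
\[
R=(\log N)^{1/d},\qquad\theta=\lambda/R^2,\qquad n_0=\lceil R^{d+3}\rceil,\qquad\beta=1/2.
\]
Let $\mathcal G_x$ be the event $\{\cV(\cN\cap(x+[-2n_0,2n_0]^d))\le sR^d\}$. For small
$\eta$, Lemma \ref{L4} gives $\p(\mathcal G_x^c)\le N^{-d-c}$. So a.s., for large $N$, the
event $\mathcal G_x$ holds for all $|x|_\infty\le N$.

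We first work at time $n_0$. Let $\zeta_i=(\tau_i-\tau_{i-1})\wedge n_0$. Let $B_i$ be the set
of sites $y\in X_{\tau_{i-1}}+[-n_0,n_0]^d$ for which $y\cdot\ell$ lies between the minimum
and the maximum of $X_j\cdot\ell$ over $\tau_{i-1}\le j<\tau_{i-1}+\zeta_i$. This set is
contained in the slab of the $i$-th block. Therefore
\[
\xi_i=\zeta_i\,1_{\{\cV(\cN\cap B_i)\le sR^d\}}
\]
is a function of that block. The set $B_1$ takes at most $(2n_0+1)^{2d}$ values, and it
contains $X_0,\dots,X_l$ when $\xi_1>l$. We apply Proposition \ref{P3} with $F=\cN\cap B$ for
each possible value $B$, and we use \eqref{radius}. For all $i$ and $1\le l<n_0$, this gives
\begin{equation}\label{truncated}
P_0(\xi_i>l)\le Ce^{-clR^{-3/2}}+Cn_0^{2d}e^{-\lambda'l/R^2}.
\end{equation}

Choose $c_1>0$ so small that $\theta l\le\frac12\chi(\nu)l^\alpha$ for $l\le c_1R^{d+2}$. We
use \eqref{tail} in this range and \eqref{truncated} above it, and obtain
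$E_0[\xi_i^2e^{\theta\xi_i}]\le C$.

On $\mathcal G_0$, every block that starts by time $n_0$ has $\xi_i=\zeta_i$. So on
$\mathcal G_0$, the inequality $\tau_k>n_0$ implies $\sum_{i\le k}\xi_i\ge n_0$. By
\eqref{reduce} and \eqref{cheb} at time $n_0$, for large $N$,
\[
P_0(\mathcal B_{n_0}(t)\cap\mathcal G_0)\le e^{-\theta n_0(1-t-2\epsilon)}.
\]
Let $1/\epsilon$ be an integer. Since $\log N=o(\theta n_0)$, we can apply Markov's
inequality, a union bound over $x$ and the Borel--Cantelli lemma. Almost surely, for large
$N$,
\[
P_{x,\omega}(\mathcal B_{n_0}(t))\le e^{-\theta n_0(1-t-3\epsilon)}\qquad
\bigl(|x|_\infty\le N,\ \ t=0,\epsilon,\dots,1-\epsilon\bigr).
\]

Put $Z=(X_{n_0}-X_0)\cdot\ell/(n_0\,v\cdot\ell)$, so that $|Z|\le C$. The process $X\cdot\ell$
is a quenched submartingale, so Azuma's inequality gives
$P_{x,\omega}(Z\le-\epsilon)\le e^{-cn_0}$. Splitting $(-\epsilon,1-\epsilon]$ into intervals
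of length $\epsilon$, we obtain
\[
E_{x,\omega}e^{\theta n_0(1-Z)}\le e^{5\epsilon\theta n_0}\qquad(|x|_\infty\le N).
\]
For $N/2<n\le N$, iterate this bound $\lfloor n/n_0\rfloor$ times and use Chebyshev's
inequality. For every $t\in[0,1)$ we get
\[
P_{0,\omega}(\mathcal B_n(t))\le\exp\{-\theta n(1-t-5\epsilon)+C\theta n_0\}.
\]
Finally, $\theta\sim\lambda(\log n)^{-2/d}$. Let $\epsilon\downarrow0$ and
$\lambda\uparrow\Lambda(\nu/d)^{2/d}$ along sequences.
\end{proof}

\section{Large deviation for the volume}
In this section we finish the proof of Theorem \ref{T4}, following the scheme of
\cite[Section 2]{Fuk07}. Let $n=R^{d+2}$ be even, and take $0<\beta<2-\gamma$. For $s>0$ put
$\sigma_s=(2\Lambda/d)s^{-1/\alpha}$. By \eqref{chi},
\begin{equation}\label{legendre}
\chi(\sigma_s)=\sigma_ss+\Lambda s^{-2/d},
\end{equation}
and $\sigma_s\le\nu$ exactly when $s\ge\chi'(\nu)$.

\begin{proof}[Proof of the upper bound]
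Let $F=\cN\cap[-n,n]^d$, and define
\[
\mathcal D_n=\bigl\{X_n=0,\ \ L_n(\widehat F^c)\le nR^{-1}(\log R)^2,\ \
\cV(F)\le R^d\log R\bigr\}.
\]
We claim that for every small $\eta$,
\begin{equation}\label{negligible}
R^{-d}\log P_0(\{X_n=0\}\setminus\mathcal D_n)\to-\infty.
\end{equation}
The last condition in $\mathcal D_n$ is covered by Lemma \ref{L4}. For the second, fix
$\lambda>0$ and let $E=\{X_n=0,\ L_n(\widehat F^c)>nR^{-1}(\log R)^2\}$. If
$P_{0,\omega}(E)\ge e^{-\lambda R^d}$, then $\varrho\le\sqrt{2\lambda}/R$ and
$\mu(\cN\setminus F)=0$. So \eqref{pocket} gives $(\log R)^2\le Cr$, which is impossible for
large $R$. This proves \eqref{negligible}.

On $\mathcal D_n$ we have
\[
|W_n|\le\cV(F)+R^{-\gamma}L_n(\widehat F^c)=\cV(F)+o(R^d),
\]
\[
L_n(W_n^c)\le R^\gamma|\widehat F|+L_n(\widehat F^c)\le nR^{-\beta}.
\]
Given $\theta<\nu$ and $\epsilon>0$, we show that for small $\eta$ and large $n$,
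\begin{equation}\label{mgf}
E_0\bigl[e^{\theta|W_n|};\mathcal D_n\bigr]\le\exp\{-(\chi(\nu-\theta)-\epsilon)R^d\}.
\end{equation}
For $\theta\ge0$ this follows from Proposition \ref{P4}, since $\mathcal D_n\subset E_n(F)$.
For $\theta<0$, let $\cM$ be an independent set of marks, each site being unmarked with
probability $e^\theta$ independently of the others. The marks do not affect the walk. The left
side of \eqref{mgf} is the probability of $\mathcal D_n\cap\{W_n\cap\cM=\emptyset\}$. On this
event $L_n(\cM)\le nR^{-\beta}$, so $E_n(F\setminus\cM)$ occurs. Since $F\setminus\cM$ is a
$(\nu-\theta)$-set, Proposition \ref{P4} again gives \eqref{mgf}.

Take $\theta=\nu-\sigma_s$, and combine Chebyshev's inequality with \eqref{return},
\eqref{legendre} and \eqref{negligible}. We obtain the bound $\exp\{-(I(s)-o(1))R^d\}$ for the
conditional probability of $\{|W_n|\ge sR^d\}$ when $s\ge\chi'(\nu)$, and for that of
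$\{|W_n|\le sR^d\}$ when $0<s\le\chi'(\nu)$. The function $I$ is monotone on each side of
$\chi'(\nu)$, so the upper bound for closed sets follows.
\end{proof}

\begin{proof}[Proof of the lower bound]
Let $0<s'<s$. Choose $(U,b)$ with $0\in U$, $|U|=s$ and $\lambda(U,b)<\Lambda(s')^{-2/d}$. On
the event $\mathcal A_n$ of \eqref{bridge}, the walk visits at most $(s+o(1))R^d$ sites. Thus
$|W_n|\le(s+o(1))R^d$ and $L_n(W_n^c)\le nR^{-\beta}$ on $\mathcal A_n$.

We use the marks once more to show that the walk almost fills $RU$. Fix $\omega$, and leave
each site unmarked with probability $e^{-\sigma_{s'}}$. Applying Proposition \ref{P4} to the
set of unmarked sites in $[-n,n]^d$, we get, uniformly in $\omega$,
\[
E_{0,\omega}\bigl[e^{-\sigma_{s'}|W_n|};\mathcal A_n\bigr]\le
\exp\{-(\chi(\sigma_{s'})-o(1))R^d\}.
\]
By Chebyshev's inequality and \eqref{legendre},
\[
P_{0,\omega}\bigl(\mathcal A_n,\ |W_n|\le s'R^d\bigr)\le
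\exp\{-(\Lambda(s')^{-2/d}-o(1))R^d\}.
\]
On $\cP_R$ this is negligible compared with \eqref{bridge}. Hence, for any $s''>s$,
\[
P_0\bigl(X_n=0,\ s'<R^{-d}|W_n|<s''\bigr)\ge
\exp\{-(\nu s+\Lambda(s')^{-2/d}+o(1))R^d\}.
\]
Divide by \eqref{return} and let $s'\uparrow s$. This gives the lower bound for every open set
containing $s$, and completes the proof of Theorem \ref{T4}.
\end{proof}

\end{document}
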